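\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\O{{\mathcal O}}
\def\J{{\mathcal J}}
\def\N{{\mathcal N}}
\def\m{{\mathfrak m}}
\def\a{{\mathfrak a}}
\def\b{{\mathfrak b}}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{questionD}{Question D}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[On complete intersection surface singularities]
{On complete intersection surface singularities and their geometric genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Kerner and N\'emethi that $4p_g<\mu$ for every isolated complete intersection surface singularity, whatever its codimension. The inequality is obtained in a sharp form, involving the multiplicity and the orders of the equations, and the cases of equality are determined. The main tool is the behavior of Jacobians along Rees divisors.
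\end{abstract}

\maketitle

\section{Introduction}

The Milnor number $\mu$ of a surface singularity counts vanishing cycles, whereas the geometric genus $p_g$ counts holomorphic two-forms that fail to extend to a resolution. In \cite{D} Durfee asked how large $p_g$ can be compared to $\mu$. Let $f=(f_1,\ldots,f_r)$ define an isolated complete intersection singularity $(Y,0)\subset(\C^{r+2},0)$ of dimension two. We always take the embedding to be minimal, so that the order $d_j$ of $f_j$ at the origin is at least $2$, and we set
\[
\kappa=\sum_{j=1}^r(d_j-1)\geq r .
\]
Let $m$ be the multiplicity of $Y$ at the origin.

Durfee conjectured that $6p_g\le\mu$. Kerner and N\'emethi \cite{KN1} found that this fails for $r\geq2$, and that no constant larger than $4$ can work for all $r$. They conjectured that
\begin{equation}\label{conj}
4p_g<\mu
\end{equation}
in every codimension, see \cite[Section~1]{KN2}. For $r=1$ this is a theorem of Koll\'ar and N\'emethi \cite{KoN}. Our main result settles all the remaining cases.

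\begin{thmA}
Let $(Y,0)$ be an isolated complete intersection surface singularity of codimension $r\geq2$. Then
\begin{equation}\label{main}
\mu+1-m\ \geq\ \Big(4+\frac{8(\kappa-r)}{(3r+1)\kappa-4r}\Big)\,p_g .
\end{equation}
Equality holds if and only if $d_1=\cdots=d_r$ and the leading forms of the $f_j$ define a smooth complete intersection curve in $\P^{r+1}$.

In particular $4p_g+m-1\le\mu$, with equality precisely when the tangent cone of $Y$ is the cone over a smooth complete intersection of $r$ quadrics.
\end{thmA}

The signature of the Milnor fiber is $4p_g-\mu-\mu_0$, where $\mu_0$ is the nullity of its intersection form \cite{D}. Theorem~A thus bounds the signature from above by $1-m-\mu_0$.

The conjecture \eqref{conj} was verified for homogeneous singularities in \cite{KN2}. See \cite{KN3} for Newton non-degenerate germs with large diagrams, and \cite{KoN} for strict complete intersections of large multiplicity and for an account of the work on hypersurfaces. When the $d_j$ coincide, the constant in \eqref{main} is the one computed for cones in \cite[Section~1]{KoN}. The strongest general result so far is due to Enokizono \cite{E1,E2}. Using slopes of fibered surfaces he proved, for $p_g>0$, that
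\begin{equation}\label{eno}
\frac{12(r+1)}{3r+1}\,p_g\le\mu+1-\chi(E),
\end{equation}
where $\chi(E)$ is the topological Euler characteristic of the exceptional curve of the minimal resolution. This shows that the signature is negative, and it gives \eqref{conj} when $\chi(E)\geq0$. It does not give \eqref{conj} in general, since $\chi(E)$ is very negative as soon as $E$ has large genus. Kerner and N\'emethi also made a conjecture in dimension three and higher; we do not address it here.

Our starting point is an idea from the work of Jonsson and Wulcan \cite{JW} on Bochner-Martinelli residue currents. They show that the residue current of an ideal, multiplied by the Jacobian of suitable generators, is a positive measure carried by the Rees divisors of the ideal. The reason is that such Jacobians have a lower bound for their order along every exceptional prime, and that the bound is attained exactly along the Rees divisors. We apply this to the maximal ideal $\m$ of $Y$. The Jacobians of pairs of coordinates generate an ideal $\J$, which for a complete intersection is the ideal of maximal minors of $df$. Since we need only orders of vanishing and total masses, we can work with intersection numbers instead of currents.

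This leads to the following inequality, which holds for Gorenstein singularities, smoothable or not. Here $e(\J)$ is the Hilbert-Samuel multiplicity and $e(\J,\m)$ the mixed multiplicity.

\begin{thmB}
Let $(Y,0)$ be a normal Gorenstein surface singularity which is neither smooth nor Du Val. On its minimal resolution let $K_0$ be the canonical cycle, $E_0$ the reduced exceptional curve, and $M_0$ the divisorial part of $\m$. Then
\[
e(\J)-e(\J,\m)+K_0^2+\chi(E_0)\ \geq\ -M_0^2\ \geq\ 1 .
\]
\end{thmB}

Theorem~B comes from an exact formula for its left hand side, see Lemma~\ref{formula}. To reach Theorem~A we combine that formula with Laufer's formula for $p_g$ and with a local inequality of Bogomolov type, which bounds $e(\J)$ by Milnor numbers. The only negative terms that occur come from base points of $\m$, and they are absorbed by the fact that $\J\subseteq\m^\kappa$.

For $r\geq2$ the constant in \eqref{eno} is not a lower bound for $\mu/p_g$, even for cones \cite{KN2}. Theorem~B shows that the error is controlled by a hyperplane section.

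\begin{thmC}
Let $(Y,0)$ be an isolated complete intersection surface singularity of codimension $r\geq1$, and let $\mu'$ be the Milnor number of a generic hyperplane section. Then
\[
12(r+1)\,p_g\le(3r+1)\,\mu+(r-1)\,\mu'-(r+1)(m-1).
\]
\end{thmC}

For $r=1$ the term $\mu'$ drops out and one gets $6p_g<\mu$ as a by-product. In particular \eqref{conj} follows from the results of this paper for all $r$. For the cones that are extremal in Theorem~A there is room to spare in Theorem~C: equality holds once its last term is doubled.

\begin{questionD}
Suppose that $r\geq2$. Does Theorem~C remain true with $(r+1)(m-1)$ replaced by $2(r+1)(m-1)$?
\end{questionD}

Sections~\ref{milnor} and~\ref{rees} collect what we need about Milnor numbers and Rees divisors. Theorem~B is proved in Section~\ref{proofB}, and Theorems~A and~C in Section~\ref{genus}, except that the verification of equality is left to Section~\ref{homog}, on cones. Section~\ref{examples} works out two examples with base points.

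\section{Milnor numbers}\label{milnor}

We use three classical formulas; \cite{Lo} is a general reference for isolated complete intersections.

Let $(Y,0)$ be an isolated complete intersection surface singularity. It is normal and Gorenstein. If $K$ is the canonical cycle and $E$ the reduced exceptional curve of a resolution, then \emph{Laufer's formula} \cite{La,W1,S} reads
\begin{equation}\label{laufer}
1+\mu=12p_g+K^2+\chi(E).
\end{equation}
The sum $K^2+\chi(E)$ is unchanged by blowing up a point, so any resolution may be used.

Next, suppose that $(g_1,\ldots,g_{k-1})$ and $(g_1,\ldots,g_k)$ define isolated complete intersections $W$ and $W'$ at $0\in\C^n$. The \emph{L\^e-Greuel formula} \cite{Le,G} states that
\begin{equation}\label{legreuel}
\mu(W)+\mu(W')=\dim_\C\O_{W,0}/I_k(dg),
\end{equation}
where $I_k$ denotes the ideal of $k\times k$ minors of a matrix. If $W'$ has dimension zero, then $\mu(W')$ is its length minus one.

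Finally, let $R=\O_{Y,0}$ and let $A:R^{r+1}\to R^r$ be a matrix such that $I_r(A)$ is $\m$-primary. Since $R$ is Cohen-Macaulay of dimension two, the theorems of Buchsbaum and Rim \cite[2.4, 4.3, 4.5]{BR}, see also \cite[Section~3]{Kl}, show that the symmetric powers of $A$ satisfy
\begin{equation}\label{br}
\dim_\C\operatorname{coker}S^kA=\frac{k^{r+1}}{(r+1)!}\,\dim_\C R/I_r(A)+O(k^r).
\end{equation}

\section{Rees divisors}\label{rees}

In this section and the next, $(Y,0)\subset(\C^n,0)$ is any singular germ of a normal Gorenstein surface. Fix a generator $\omega$ of its canonical module.

\subsection{Cycles on a resolution}

Let $\pi:X\to Y$ be a resolution and $E=\sum E_i$ its reduced exceptional curve. We do not assume that $E$ has normal crossings. The curve $E$ is connected, and the intersection form is negative definite on cycles supported on it. Let $K=\sum k_iE_i$ be the divisor of $\pi^*\omega$.

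An $\m$-primary ideal $\a$ factors on $X$ as $\a\O_X=\a'\cdot\O_X(-Z(\a))$, where $Z(\a)$ is a cycle and $\a'$ has finitely many zeros. We call $\a'$ the \emph{base ideal} and its zeros the \emph{base points} of $\a$. We have $Z(\a)\cdot E_i\le0$ for all $i$. If $\a$ and $\b$ have no base points on $X$, then
\[
e(\a)=-Z(\a)^2\quad\text{and}\quad e(\a,\b)=-Z(\a)\cdot Z(\b).
\]
Write
\[
M=Z(\m)=\sum m_iE_i\quad\text{and}\quad c_i=-M\cdot E_i\geq0 .
\]
Suppose that $\m$ has no base points. Then $\Psi=[z_1:\cdots:z_n]:X\to\P^{n-1}$ is holomorphic and $c_i$ is the degree of $\Psi^*\O(1)$ on $E_i$. The primes $E_i$ that are not contracted by $\Psi$, that is, those with $c_i>0$, are the \emph{Rees divisors} of $\m$; compare \cite[Section~3]{JW}. The multiplicity is distributed over them as $m=-M^2=\sum c_im_i$.

\subsection{Jacobians}

Define holomorphic functions $\Delta_{kl}$ on $Y$ by
\[
dz_k\wedge dz_l=\Delta_{kl}\,\omega,
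\]
and let $\J$ be the ideal they generate. They have no common zero outside the origin. If $Y$ is a complete intersection and $\omega$ is the Poincar\'e residue of $dz_1\wedge\cdots\wedge dz_n/(f_1\cdots f_r)$, then $\pm\Delta_{kl}$ is the maximal minor of $df$ that omits columns $k$ and $l$. Let $D=\sum D_iE_i$ be the divisorial part of $\J\O_X$, and set
\begin{equation}\label{TN}
N=M-E,\qquad T=D+K-M .
\end{equation}

The next lemma is the computation behind \cite[Lemmas~3.6 and~4.3]{JW}, carried out on a singular surface. For related uses of it see \cite{BFP}.

\begin{lma}\label{jac}
On every resolution $0\le N\le T$. If $\m$ has no base points and $E_i$ is a Rees divisor of $\m$, then $D_i+k_i=2m_i-1$. Consequently $M\cdot T=M\cdot N$ when $\m$ has no base points.
\end{lma}

\begin{proof}
Near a general point of $E_i$ write $E_i=\{u=0\}$ and $z_l=u^{m_i}z_l'$. Then
\[
dz_k\wedge dz_l=m_iu^{2m_i-1}\,du\wedge(z_k'\,dz_l'-z_l'\,dz_k')+u^{2m_i}\,dz_k'\wedge dz_l' .
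\]
This form has order at least $2m_i-1$ along $E_i$. Its order is exactly $2m_i-1$ if $[z_k':z_l']$ is nonconstant on $E_i$, and such a pair $k,l$ exists when $E_i$ is a Rees divisor. The least order of these forms is $D_i+k_i$. Hence $T-N=D+K-2M+E$ is effective and contains no Rees divisor. The last assertion follows since $M\cdot E_i=0$ for the other primes.
\end{proof}

On the minimal resolution $K\cdot E_i\geq0$ for all $i$, and so $K\le0$. The lemma then gives $D\geq M$. In particular $\J$ is $\m$-primary.

\subsection{Base points}\label{base}

Let $X_0$ be the minimal resolution; cycles on it carry the subscript $0$. Blow up base points of $\m$ or $\J$, one at a time, until there are none left. We obtain a sequence of blowups $\sigma:X\to X_0$, possibly empty.

At the center of the $j$th blowup, let $a_j$ and $b_j$ be the orders of the base ideals of $\J$ and $\m$, respectively, and let $\nu_j\geq1$ be the multiplicity of the reduced exceptional curve. Note that $(a_j,b_j)\neq(0,0)$. Let $F_j$ be the total transform on $X$ of the $j$th exceptional curve. The $F_j$ are orthogonal to each other and to all pullbacks from $X_0$, and $F_j^2=-1$. We have
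\begin{equation}\label{transf}
\begin{aligned}
D&=\sigma^*D_0+\sum a_jF_j, & M&=\sigma^*M_0+\sum b_jF_j,\\
K&=\sigma^*K_0+\sum F_j, & E&=\sigma^*E_0-\sum(\nu_j-1)F_j .
\end{aligned}
\end{equation}
In particular
\begin{equation}\label{mb}
m=-M_0^2+\sum b_j^2,
\end{equation}
and, as $-M_0\cdot N_0\geq0$,
\begin{equation}\label{MN}
-M\cdot N=-M_0\cdot N_0+\sum b_j(b_j+\nu_j-1)\geq\sum b_j^2 .
\end{equation}

\section{Proof of Theorem B}\label{proofB}

We keep the notation of Section~\ref{base}. Consider the invariant
\begin{equation}\label{Q}
Q=e(\J)-e(\J,\m)-m+K^2+\chi(E),
\end{equation}
and put
\[
\Phi_0=\chi(E_0)+(K_0+E_0)\cdot M_0+2K_0\cdot T_0-T_0^2 .
\]

\begin{lma}\label{formula}
We have that
\[
Q=\Phi_0+\sum_j\big((a_j-b_j)^2+(\nu_j-2)b_j\big).
\]
\end{lma}

\begin{proof}
On $X$ we have $D-M=T-K$, and so
\[
e(\J)-e(\J,\m)=-D\cdot(D-M)=-(T-K)^2-M\cdot(T-K).
\]
Since $-m=M^2$, this gives
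\[
Q=\chi(E)+2K\cdot T-T^2+M\cdot(K+M-T).
\]
By Lemma~\ref{jac}, $M\cdot(M-T)=M\cdot(M-N)=M\cdot E$. Therefore
\[
Q=\chi(E)+(K+E)\cdot M+2K\cdot T-T^2 .
\]
Now substitute \eqref{transf}. The coefficient of $F_j$ is $2-\nu_j$ in $K+E$ and $t_j=a_j-b_j+1$ in $T$, and each blowup increases $\chi(E)$ by one. The $j$th blowup thus contributes $1+(\nu_j-2)b_j-2t_j+t_j^2$, which is the term in the statement.
\end{proof}

The proof of the next lemma singles out chains of rational curves at the ends of the dual graph, as one does when computing Zariski decompositions on open surfaces \cite{F}.

\begin{lma}\label{positive}
If $(Y,0)$ is not Du Val, then $\Phi_0\geq0$.
\end{lma}

\begin{proof}
Everything takes place on $X_0$, and we drop the subscript. By a $(-2)$-curve we mean a smooth rational curve of self-intersection $-2$. We have $K\cdot E_i\geq0$, with equality exactly for the $(-2)$-curves. By assumption not all the $E_i$ are $(-2)$-curves. Set
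\[
n_i=m_i-1,\qquad \delta_i=E_i\cdot(E-E_i),\qquad w_i=(3K+E)\cdot E_i .
\]

We first make three estimates. Comparing $E$ with its normalization and using adjunction, one finds
\[
\chi(E)+(K+E)\cdot E=\sum_{p\in E}\mu(E,p)\geq s,
\]
where $s$ is the number of singular points of $E$. Next, $K\cdot T\geq K\cdot N$ by Lemma~\ref{jac}. Finally, if $T=\sum\zeta_im_iE_i$, then the relations $-m_iE_i^2=c_i+\sum_{j\neq i}m_jE_i\cdot E_j$ give
\[
-T^2=\sum_ic_im_i\zeta_i^2+\sum_{i<j}(E_i\cdot E_j)\,m_im_j(\zeta_i-\zeta_j)^2\geq\sum_i\frac{c_in_i^2}{m_i},
\]
because $\zeta_im_i\geq n_i\geq0$. As $M=E+N$, we conclude that
\begin{equation}\label{three}
\Phi_0\geq s+\sum_iw_in_i+\sum_i\frac{c_in_i^2}{m_i}.
\end{equation}

By adjunction $w_i=2p_a(E_i)-2+\delta_i+2K\cdot E_i$. Thus $w_i=\delta_i-2$ if $E_i$ is a $(-2)$-curve, and $w_i\geq\delta_i$ otherwise. Since $E$ is connected and is not a single $(-2)$-curve, $w_i$ is negative only when $E_i$ is a $(-2)$-curve with $\delta_i=1$, and then $w_i=-1$.

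Label such a curve $E_1$. Its neighbor is unique; follow the chain $E_1,E_2,\ldots$ for as long as it continues through $(-2)$-curves with $\delta_i=2$. We obtain a \emph{tail} $E_1,\ldots,E_k$ of $(-2)$-curves, attached to a curve $E_{k+1}$ which we call its \emph{root}. The root is not a $(-2)$-curve with $\delta_{k+1}\le2$, since $E$ is not a chain of $(-2)$-curves. Different tails are disjoint, and no root belongs to a tail.

If $E_j$ is the root of $t\geq1$ tails, then
\begin{equation}\label{root}
w_j\geq t/2 .
\end{equation}
Indeed, if $E_j$ is not a $(-2)$-curve, then $w_j\geq\delta_j\geq t$. If it is one, then $\delta_j\geq3$. Moreover $t\le\delta_j-1$, for otherwise $E$ would consist of $E_j$ and these tails. Hence $w_j=\delta_j-2\geq(\delta_j-1)/2\geq t/2$.

It remains to compensate the term $-n_1$ that each tail contributes to \eqref{three}. Along the tail $c_i=2m_i-m_{i-1}-m_{i+1}$, with the convention $m_0=0$.

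If $c_1=\cdots=c_k=0$, then $m_{k+1}=(k+1)m_1\geq2m_1$, so that $n_1\le n_{k+1}/2$. By \eqref{root}, the term $w_{k+1}n_{k+1}$ takes care of all tails of this kind with the given root.

Otherwise let $l\le k$ be the first index with $c_l>0$. Then $m_l=lm_1$ and
\[
1+\frac{c_ln_l^2}{m_l}\geq1+(m_l-2)\geq n_1 .
\]
Here the summand $1$ is supplied by the singular point $E_1\cap E_2$, which is different for different tails. So the right hand side of \eqref{three} is nonnegative.
\end{proof}

The two lemmas and \eqref{mb} give
\[
Q\geq-\sum b_j\geq-\sum b_j^2=-m-M_0^2 .
\]
In view of \eqref{Q}, this is Theorem~B.

\section{The geometric genus}\label{genus}

We return to a complete intersection $Y=\{f_1=\cdots=f_r=0\}$. Let $X$ be the resolution from Section~\ref{base}. We need three lemmas relating $\J$ to $\mu$, $\mu'$ and $\kappa$.

Choose generic linear coordinates. The zero divisor of $z_1$ on $X$ is $M+\widetilde C$. By Bertini's theorem $\widetilde C$ meets $E$ transversally, at smooth points of $E$, and $c_i$ of these points lie on $E_i$. We may assume that $z_2$ generates $\m\O_X$ at each of them. At such a point of $E_i$ there are therefore local coordinates $(u,v)$ with
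\begin{equation}\label{coord}
z_1=u^{m_i}v,\qquad z_2=u^{m_i}.
\end{equation}
The curve $C=Y\cap\{z_1=0\}$ is a reduced complete intersection, with Milnor number $\mu'$. Its branches correspond to these points, and each branch is parametrized injectively by $u$, on $\{v=0\}$.

\begin{lma}\label{section}
We have that $e(\J,\m)=\mu'+m-1$.
\end{lma}

\begin{proof}
In the coordinates \eqref{coord}, $dz_1\wedge dz_2=m_iu^{2m_i-1}dv\wedge du$. Since $E_i$ is a Rees divisor, Lemma~\ref{jac} shows that $\Delta_{12}$ is a unit times $u^{D_i}$. On the corresponding branch of $C$, the functions $\Delta_{12}$ and $z_2$ thus have orders $D_i$ and $m_i$. Summing over the branches,
\[
\dim_\C\O_{C,0}/(\Delta_{12})=\sum c_iD_i=-M\cdot D,\qquad \dim_\C\O_{C,0}/(z_2)=m .
\]
Now apply \eqref{legreuel} to $(f,z_1,z_2)$.
\end{proof}

The inclusion $\J\subseteq\m^\kappa$ gives $D\geq\kappa M$. Along the Rees divisors more is true. The argument below is the classical one by which a Jacobian determinant is shown to lie in the different; compare \cite{LS}.

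\begin{lma}\label{order}
If $E_i$ is a Rees divisor of $\m$, then $D_i\geq\kappa m_i+m_i-1$. Consequently
\[
-M\cdot(D-\kappa M)\geq\sum b_j^2 .
\]
\end{lma}

\begin{proof}
Take a branch of $C$ belonging to $E_i$, and write it as
\[
z_2=u^{m_i},\qquad (z_3,\ldots,z_{r+2})=u^{m_i}w(u),
\]
with $w(u)\in\C^r$ holomorphic. The functions $g_j(s,w)=s^{-d_j}f_j(0,s,sw)$ are holomorphic near $(0,w(0))$ and vanish at $(u^{m_i},w(u))$. On the branch
\[
\Delta_{12}=\pm u^{\kappa m_i}\det(\partial g/\partial w)(u^{m_i},w(u)).
\]
By the proof of Lemma~\ref{section}, the left hand side has order $D_i$.

Choose a holomorphic $r\times r$ matrix $h$ such that
\[
g(s,w')-g(s,w)=h(s,w,w')\,(w'-w).
\]
Then $h(s,w,w)=\partial g/\partial w$. Let $H(u,u')=\det h(u^{m_i},w(u),w(u'))$, and let $\zeta\neq1$ be an $m_i$th root of unity. Both $w(u)$ and $w(\zeta u)$ are zeros of $g(u^{m_i},\cdot)$. They are distinct for $u\ne0$, because the parametrization is injective. Hence $H(u,\zeta u)\equiv0$. It follows that $H$ is divisible by $\prod_{\zeta\neq1}(u'-\zeta u)$, so that $H(u,u)$ has order at least $m_i-1$. This proves the first assertion.

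Multiplying by $c_i$ and summing over $i$ gives $-M\cdot(D-\kappa M)\geq-M\cdot N$. The second assertion now follows from \eqref{MN}.
\end{proof}

For $r=1$ Teissier \cite{T} proved that $e(\J)=\mu+\mu'$. In higher codimension we use the following substitute. It is a version of Bogomolov's inequality for the image of the Jacobian matrix; see \cite{W2} for Chern classes in this local setting.

\begin{lma}\label{bogomolov}
We have that
\begin{equation}\label{bog}
\mu+\mu'\geq\frac{r+1}{2r}\,e(\J).
\end{equation}
If equality holds, then $e(\J)\geq r^2(\max_jd_j-1)^2m$.
\end{lma}

\begin{proof}
Order the equations so that $d_1$ is the largest order. Let $A$ be the $r\times(r+1)$ matrix over $R=\O_{Y,0}$ obtained from $df$ by deleting the first column. By \eqref{legreuel}, applied to $(f,z_1)$,
\begin{equation}\label{colength}
\mu+\mu'=\dim_\C R/I_r(A).
\end{equation}
Let $A_j$ consist of the first $j$ rows of $A$. The ideals $I_j(A_j)$ contain $I_r(A)$, so they are $\m$-primary. For this proof only, blow up $X$ further so that none of them has base points.

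Let $\N_j\subseteq\O_X^j$ be the image of $A_j$. Locally one maximal minor of $A_j$ divides all the others. By Cramer's rule $\N_j$ is therefore locally free of rank $j$, with determinant $I_j(A_j)\O_X$. The projection $\N_j\to\N_{j-1}$, where $\N_0=0$, is surjective. Its kernel is an invertible ideal sheaf $\O_X(-Z_j)$, with $Z_j$ an effective cycle. Taking determinants,
\[
Z_1=Z(I_1(A_1)),\qquad Z:=Z_1+\cdots+Z_r=Z(I_r(A)).
\]

Write $\N=\N_r$. In suitable local frames the inclusion $\N\subseteq\O_X^r$ is triangular, with equations of the $Z_j$ on the diagonal. Order the monomials of degree $k$ lexicographically. Then $\mathcal Q_k=S^k(\O_X^r)/S^k\N$ has a filtration whose quotients are the structure sheaves of the cycles $Z_\beta=\sum\beta_jZ_j$, for $|\beta|=k$. By Riemann-Roch,
\[
\chi(\mathcal Q_k)=-\frac12\sum_{|\beta|=k}Z_\beta\cdot(Z_\beta+K)
=-\frac{k^{r+1}}{(r+1)!}\sum_{i\le j}Z_i\cdot Z_j+O(k^r).
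\]
Here we used that the sum of $\beta_i\beta_j$ over $|\beta|=k$ is $k^{r+1}/(r+1)!+O(k^r)$ for $i\ne j$, and twice that for $i=j$.

The sheaf $S^k\N$ is a quotient of $\binom{k+r}{r}$ copies of $\O_X$. Since the fibers of $\pi$ have dimension at most one, $R^1\pi_*$ is right exact, and so
\[
\dim_\C R^1\pi_*S^k\N\le\tbinom{k+r}{r}\,p_g=O(k^r).
\]
Moreover $\pi_*\O_X=\O_Y$, and the image of $S^kA$ is contained in $\pi_*S^k\N$. The long exact sequence for $\mathcal Q_k$ now gives
\[
\dim_\C\operatorname{coker}S^kA\geq h^0(\mathcal Q_k)-O(k^r)\geq\chi(\mathcal Q_k)-O(k^r).
\]
Comparing with \eqref{br} and \eqref{colength} we get
\[
\mu+\mu'\geq-\sum_{i\le j}Z_i\cdot Z_j=-\frac{r+1}{2r}Z^2-\frac12\sum_j\Big(Z_j-\frac Zr\Big)^2\geq-\frac{r+1}{2r}Z^2 .
\]
Finally $-Z^2=e(I_r(A))\geq e(\J)$, since $I_r(A)\subseteq\J$. This proves \eqref{bog}.

If equality holds, then $Z=rZ_1$ and $e(\J)=-Z^2=r^2e(I_1(A_1))$. As $I_1(A_1)\subseteq\m^{d_1-1}$, the last statement follows.
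\end{proof}

Let us abbreviate
\[
x=e(\J),\qquad y=e(\J,\m),\qquad \mu_*=\mu+1-m .
\]
Lemmas~\ref{section} and~\ref{bogomolov} give
\begin{equation}\label{one}
\mu_*\geq\frac{r+1}{2r}\,x-y,
\end{equation}
and by \eqref{Q} Laufer's formula \eqref{laufer} becomes
\begin{equation}\label{two}
12p_g=\mu_*+x-y-Q .
\end{equation}

\begin{proof}[Proof of Theorem C]
A Du Val singularity has $r=1$, $m=2$, $p_g=0$ and $\mu\geq1$, so the inequality holds. Otherwise $Q\geq1-m$ by Theorem~B. By \eqref{one} and Lemma~\ref{section},
\[
x-y\le\frac{2r}{r+1}\,\mu_*+\frac{r-1}{r+1}\,(\mu'+m-1).
\]
Inserting both estimates in \eqref{two} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem A]
Since $r\geq2$, the embedding dimension is at least four and $Y$ is not Du Val. In particular $p_g>0$, as rational Gorenstein singularities are Du Val. Set
\begin{equation}\label{constants}
\epsilon=\frac{r-1}{(r+1)\kappa-2r}>0,\qquad \lambda=1+\kappa\epsilon .
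\end{equation}
One checks that $\frac{r+1}{2r}\lambda=1+\epsilon$, and that $12/(1+\lambda)$ is the constant in \eqref{main}. So we must show that $(1+\lambda)\mu_*\geq12p_g$. By \eqref{one} and \eqref{two},
\begin{equation}\label{start}
(1+\lambda)\mu_*-12p_g=\lambda\mu_*-(x-y)+Q\geq Q+\epsilon(x-\kappa y).
\end{equation}

Let $G=D-\kappa M$. By \eqref{transf} and Lemma~\ref{order},
\[
x-\kappa y=-G^2-\kappa M\cdot G\geq-G_0^2+\sum_j\big((a_j-\kappa b_j)^2+\kappa b_j^2\big).
\]
Together with Lemma~\ref{formula}, and since $\nu_j\geq1$, this gives
\begin{equation}\label{final}
(1+\lambda)\mu_*-12p_g\geq\Phi_0-\epsilon G_0^2+\sum_jq(a_j,b_j),
\end{equation}
where
\[
q(a,b)=(a-b)^2+\epsilon(a-\kappa b)^2+\kappa\epsilon b^2-b .
\]

We claim that $q(a,b)>0$ for all pairs $(a,b)\ne(0,0)$ of nonnegative integers. This is clear if $b=0$. If $b\geq1$, minimize over real $a$ and use that $\epsilon/(1+\epsilon)=(r-1)/((r+1)(\kappa-1))$. The result is
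\[
q(a,b)\geq\theta b^2-b,\qquad\text{where}\quad\theta=\frac{(r-1)(\kappa-1)}{r+1}+\kappa\epsilon .
\]
If $\kappa=2$, then $r=2$ and $\theta=4/3$. If $\kappa\geq3$, then $\kappa\epsilon>(r-1)/(r+1)$ yields $\theta>(r-1)\kappa/(r+1)\geq1$. The claim follows.

By Lemma~\ref{positive} and negative definiteness, every term on the right hand side of \eqref{final} is nonnegative. This proves \eqref{main}.

Suppose now that equality holds in \eqref{main}. Then the sum in \eqref{final} is empty, so $X=X_0$, and also $G=0$. Hence
\begin{equation}\label{equal}
\J\O_X=\m^\kappa\O_X=\O_X(-\kappa M)
\end{equation}
and $e(\J)=\kappa^2m$. Equality must hold in \eqref{bog} as well, so Lemma~\ref{bogomolov} gives $\kappa\geq r(\max d_j-1)$. Thus all the $d_j$ are equal, say to $d$.

Let $f^{(d)}$ be the tuple of leading forms and $V\subset\P^{r+1}$ its zero scheme. Near a point $p\in E$ write $z=tz'$, where $t$ generates $\m\O_X$. On $E$ we have $f^{(d)}(z')=f/t^d=0$, and the functions $\pm\Delta_{kl}/t^\kappa$ restrict to the maximal minors of $df^{(d)}$ at $z'$. By \eqref{equal} one of them is nonzero at $p$. So $V$ is a smooth curve near each point of $\Psi(E)$. Since $\Psi(E)$ is a connected curve, it is open and closed in $V$. But a subset of $\P^{r+1}$ cut out by $r$ equations is connected, see \cite[Section~3.3]{Laz}. Hence $V$ is a smooth complete intersection curve.

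The converse is Lemma~\ref{cones} below. The last assertion of the theorem follows because $p_g>0$, and because the constant in \eqref{main} equals $4$ only when all $d_j=2$. In that case, if the quadratic forms define a smooth complete intersection, then they define the tangent cone; and if the tangent cone is such an intersection of $r$ quadrics, then $2^r=m\geq\prod d_j$, so all $d_j=2$, and the quadratic forms of the $f_j$ generate its ideal.
\end{proof}

\section{The homogeneous case}\label{homog}

Let $Y$ be the cone over a smooth complete intersection curve $V\subset\P^{r+1}$ of multidegree $(d,\ldots,d)$, with $r\geq2$. Then $m=d^r$ and $\kappa=r(d-1)$. By \cite{KN2}, see also \cite[Section~1]{KoN},
\[
\frac{p_g}{\kappa m}=\frac{d-2}{6}+\frac{(r-1)(d-1)}{8},\qquad
\frac{\mu_*}{\kappa m}=d-2+\frac{(r-1)(d-1)}{2}.
\]
Hence
\[
\frac{\mu_*}{p_g}=\frac{12\big((r+1)(d-1)-2\big)}{(3r+1)(d-1)-4},
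\]
which is the constant in \eqref{main}. It increases from $4$ at $d=2$ towards the constant in \eqref{eno} as $d\to\infty$.

In our terms, the blowup of the origin is the minimal resolution, $M=E=V$ is the only Rees divisor, $D=\kappa E$ and $K=(1-\kappa)E$. Thus $T=0$ and $Q=0$, and \eqref{bog} is an equality. Repeating the proof of Theorem~C with these values gives the equality mentioned before Question~D.

\begin{lma}\label{cones}
Suppose that $r\geq2$, that $d_1=\cdots=d_r=d$, and that the leading forms of the $f_j$ define a smooth complete intersection curve $V$. Then equality holds in \eqref{main}.
\end{lma}

\begin{proof}
Let $Y'$ be the cone over $V$. Both $Y$ and $Y'$ are resolved by blowing up the origin, with exceptional curve $V$ and normal bundle $\O_V(-1)$. They therefore have the same $m$, $K^2$ and $\chi(E)$. The family $t^{-d}f(tz)$ deforms $Y'$ to $Y$, so $\mu(Y)\le\mu(Y')$ by semicontinuity. With $\lambda$ as in \eqref{constants}, Laufer's formula gives
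\[
(1+\lambda)\mu_*-12p_g=\lambda\mu_*-m+K^2+\chi(E).
\]
This number is zero for $Y'$, and hence at most zero for $Y$. By \eqref{main} it is zero.
\end{proof}

\section{Examples}\label{examples}

\begin{ex}
Suppose that $r\geq2$, that all $d_j=d$, and that the leading forms define a reduced curve $V$ whose singularities are $s$ nodes. Choose the terms of degree $d+1$ generically. Then the blowup of the origin is smooth and is the minimal resolution. On it $M_0=E_0=V$, $D_0=\kappa E_0$ and $K_0=(1-\kappa)E_0$. Hence $T_0=0$ and $\Phi_0=s$.

The ideal $\m$ has no base points. At a node we may take $z_1=uv$, $z_2=uz_1$ and $z_3=vz_1$ in local coordinates $(u,v)$, and one finds that the base ideal of $\J$ is $(u,v)$. There are no other base points. So $\sigma$ consists of $s$ blowups with $(a_j,b_j,\nu_j)=(1,0,2)$, and Lemma~\ref{formula} gives $Q=2s$.

Here $\chi(E_0)=s-(\kappa-2)m$. Whenever $s<(\kappa-2)m$ this is negative, which is the range where \eqref{eno} does not directly give \eqref{conj}.
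\end{ex}

\begin{ex}
Base points of $\m$ do occur on the minimal resolution. Let $f=z_1^2+z_2^3+z_3^6$. Then $E_0$ is an elliptic curve with $E_0^2=-1$, and $K_0=-E_0$, $M_0=E_0$. The ideal $\J=(z_1,z_2^2,z_3^5)$ has $D_0=3E_0$. Thus $T_0=E_0$ and $\Phi_0=3$.

The ideal $\m$ has one base point, with $(a,b,\nu)=(0,1,1)$. The ideal $\J$ has three, with $(a,b,\nu)=(1,0,1)$. Lemma~\ref{formula} gives $Q=3+0+3=6$. This agrees with \eqref{Q}, since $e(\J)=12$, $e(\J,\m)=3$ and $m=2$. With $\mu=10$, formula \eqref{two} returns $12p_g=9+9-6=12$.
\end{ex}

\def\listing#1#2#3{{\sc #1}:\ {\it #2},\ #3.}

\end{document}
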